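\documentclass[11pt,twoside]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\La}{\Lambda}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Det}{Det}
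\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\ver}{ver}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Conj}{Conj}

\begin{document}

\title[The non-commutative main conjecture at the prime $2$]{The non-commutative main conjecture for totally real fields at the prime $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $2$-adic equivariant main conjecture, apart from its uniqueness assertion, for every totally real Galois extension of a number field $K$ which is finite over the cyclotomic $\Z_2$-extension of $K$. Nothing is assumed about the Galois group or about $\mu$-invariants. The abelian case comes from a theorem of Dasgupta, Kakde and Silliman. The passage to non-abelian groups rests on a division argument in Laurent series rings with Artinian coefficients. As an application we obtain the $2$-part of the minus equivariant Tamagawa number conjecture for all Galois CM extensions, and of the equivariant Birch--Tate conjecture for all totally real Galois extensions.
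\end{abstract}
\maketitle

\section*{Introduction}

Let $K$ be a totally real number field and $\cL/K$ a totally real Galois extension which is finite over the cyclotomic $\Z_p$-extension of $K$. Let $\cG$ be its Galois group and $\cQ(\cG)$ the total ring of fractions of $\Z_p[[\cG]]$. The main conjecture of non-commutative Iwasawa theory (\cite{RW11}, \cite{FK}) asks for an element $\zeta\in K_1(\cQ(\cG))$ such that
\[\Det(\zeta)=\Phi_S\qquad\text{and}\qquad\partial(\zeta)=[C_S].\]
Here $\Phi_S$ collects the $p$-adic Artin $L$-functions, and the complex $C_S$ computes the $S$-ramified Iwasawa module. For odd $p$ and vanishing $\mu$-invariant this refinement of Wiles' theorem \cite{Wi} is due to Ritter and Weiss \cite{RW11} and to Kakde \cite{Ka}. Johnston and Nickel \cite{JN} removed the condition on $\mu$ when $p$ is odd and $\cG$ has an abelian Sylow $p$-subgroup.

The prime $2$ is excluded from these three papers. Flach \cite{Fl} treated it for abelian extensions of $\Q$. Dasgupta, Kakde and Silliman \cite{DKS}, building on \cite{DKSW}, proved the minus part of the equivariant Tamagawa number conjecture (ETNC) for abelian CM extensions without inverting $2$. In the non-abelian case Roblot and Weiss \cite{RoW} gave numerical evidence for a $2$-adic main conjecture, and the congruences between pseudomeasures in \cite{RW10} allow $p=2$. But as far as we know the conjecture has remained open at $2$, even if $\mu$ is assumed to vanish. Our main result, Theorem \ref{main}, is that for $p=2$ the element $\zeta$ always exists. We do not discuss whether it is unique; on that question see \cite{RW26}.\\

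We follow the strategy of Burns and Kato (cf.\ \cite{Bu}). One divides the abelian pseudomeasures by the characteristic elements coming from $C_S$ and shows that the quotients satisfy certain congruences. Numerators and denominators satisfy these congruences separately, but the denominators may be zero divisors modulo the ideals in question. For $p=2$ the real places always cause this to happen, and a positive $\mu$-invariant does so too.

The tool which permits the division comes from Schneider and Venjakob \cite{SV}. They found that, over an Artinian coefficient ring, localising a skew power series ring at its canonical Ore set amounts to inverting the variable $t$. In section 1 we note that the resulting poles have bounded order. Consequently cancellation remains possible in the group ring of a large finite cyclic group with generator $1+t$, see Proposition \ref{cancel}. Our $t$ will not be the cyclotomic variable, but the variable of an auxiliary tamely ramified extension.\\

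Section 2 replaces the descriptions of $K_1$ in \cite{RW11} and \cite{Ka}, which require $p$ to be odd. Proposition \ref{criterion} says that one family of two-term congruences forces a function on characters to be a determinant, provided the congruences hold on a suitable covering group. Class field theory supplies such coverings. Enlarging the extension in order to kill an obstruction is a device that Fukaya and Kato \cite{FK} use for $SK_1$.\\

In section 3 we state the conjecture precisely and deduce its abelian case from \cite{DKS}. In section 4 we split off the contribution of the real places and construct the auxiliary extension, see Proposition \ref{tame}. The ramified primes are chosen in the manner of Taylor and Wiles \cite{TW}; tame towers of this kind also occur in the work of Kriz and Nordentoft \cite{KN}. The main theorem follows.\\

Finally, in section 5 we descend to finite level. Theorem \ref{etnc} extends the $2$-part of the theorem of \cite{DKS} to all Galois CM extensions and gives the corresponding statement at negative integers.

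Throughout, $\cO$ is the ring of integers of a finite unramified extension $F/\Q_2$, with residue field $\F$ and Frobenius $\sigma$. For a profinite group $G$ we write $R(G)$ for the group of virtual $\overline{\Q}_2$-characters with open kernel. Homomorphisms and cohomology are continuous.

\section{Cancellation in group rings}

Let $\Delta_n$ be a cyclic group of order $2^n$. In a group ring of $\Delta_n$ we write a fixed generator as $1+t$.

\subsection{Artinian coefficients}

The following lemma is a quantitative form of the commutative case of \cite[\S 2.2]{SV}.

\begin{lem}\label{artin}
Let $R$ be a commutative Artinian local ring with maximal ideal $\fn$ and residue characteristic $2$, and let $d\geq0$. There is an $n$ with $2^n>d$, equal to $0$ if $d=0$, with the following property. If $m\in R[\Delta_n]$ is congruent modulo $\fn$ to a unit multiple of $t^d$, then every $x\in R[\Delta_n]$ with $xm=0$ has augmentation zero.
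\end{lem}

\begin{proof}
Let $\fn^e=0$. As $2$ is nilpotent in $R$, there is a least $n$ such that $(1+t)^{2^n}=1$ in $R[t]/(t^{de+1})$. Reduction modulo $\fn$ shows that $2^n>de$. Lift $m$ to a polynomial. In $R[[t]]$ it has the form $at^d+\nu$ with a unit $a$ and $\nu\in\fn[t]$. It is therefore invertible in $R((t))$, with inverse
\[\sum_{j=0}^{e-1}(-\nu)^j(at^d)^{-j-1}\in t^{-de}R[[t]].\]
So $m$ divides $t^{de}$ in the quotient $R[t]/(t^{de+1})$ of $R[\Delta_n]$. There we get $xt^{de}=0$, which means that the constant term of $x$ vanishes.
\end{proof}

\subsection{Iwasawa algebras modulo traces}

Let $\Gamma\cong\Z_2$, and let $\E$ be the field of fractions of $\F[[\Gamma]]=\F[[T]]$. Let $A$ be an abelian pro-$2$ group with a homomorphism $A\to\Gamma$ having finite kernel and open image. Let $Q\neq1$ be a finite $2$-group acting on $A$ so that this homomorphism is $Q$-invariant. Put
\[R:=\cO[[A]]^Q/\tr_Q\cO[[A]].\]
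The natural map $\cO[[A]]\to\E$ induces a map $R\to\E$.

\begin{prop}\label{cancel}
For every $d\geq0$ there is an $n$, equal to $0$ if $d=0$, with the following property. If the image of $m\in R[\Delta_n]$ in $\E[\Delta_n]$ is a unit multiple of $t^d$, then every $x\in R[\Delta_n]$ with $xm=0$ has augmentation zero.
\end{prop}

\begin{proof}
Choose an open subgroup $\Gamma_0\cong\Z_2$ of $A$ fixed pointwise by $Q$, with generator $\gamma$. If $q\in Q$ stabilises a coset $a\Gamma_0$, then $q(a)a^{-1}\in\Gamma_0$ has trivial image in $\Gamma$, so $q(a)=a$. Hence $\cO[[A]]$ has a $Q$-stable basis over $\cO[[\Gamma_0]]$, and $R$ is a finite direct sum of modules $\cO[[\Gamma_0]]/(2^j)$. Thus $R$ embeds in $R':=R[(\gamma-1)^{-1}]$, and $R'$ is Artinian.

A power of the kernel of $\cO[[A]]\to\E$ lies in $|Q|\cO[[A]]$, and the invariant elements of the latter ideal are traces. So $R'\to\E$ has nilpotent kernel. Therefore $R'$ is local with residue field contained in $\E$, and Lemma \ref{artin} applies to it.
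\end{proof}

\section{Determinants over $2$-adic group rings}

Let $G$ be a profinite group. For a square matrix $M$ over $\cO[[G]]$ and an open subgroup $U$ let $M_U\in\cO[[U^\ab]]$ be the determinant of $M$ acting on the representation induced from $U\to\cO[[U^\ab]]^\times$. We call a homomorphism $u:R(G)\to\overline{\Z}_2^\times$ {\em $\cO$-admissible} if for every open $U$ there is a unit $u_U\in\cO[[U^\ab]]$ with
\[u(\Ind_U^G\theta)=\theta(u_U)\quad\text{for all linear characters $\theta$ of $U$ of finite order.}\]
By Brauer induction $u$ is then determined by the family $(u_U)$ and is $\Gal(\overline{\Q}_2/F)$-equivariant. Every $v\in\cO[[G]]^\times$ gives an example $\det(v):\chi\mapsto\det\rho_\chi(v)$, where $\rho_\chi$ affords $\chi$. Its family is $(v_U)$.

\subsection{A two-term congruence}

Let $P$ be a pro-$2$ group. A {\em cyclic pair} $(V,W)$ consists of open subgroups $V\lhd W$ of $P$ such that $Q=W/V$ is cyclic and non-trivial. Let $V_1/V$ be the subgroup of order $2$ in $Q$. Let
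\[\Ver:\cO[[V_1^\ab]]\to\cO[[V^\ab]]\]
be the $\sigma$-semilinear ring homomorphism extending the transfer $\ver$, and let $\ft$ be the closed ideal $\tr_Q\cO[[V^\ab]]$ of $\cO[[V^\ab]]^Q$. For a family $x_U\in\cO[[U^\ab]]$ compatible with conjugation we consider the following property.\\

\noindent{\bf Condition (C):} For every cyclic pair one has $x_V\equiv\Ver(x_{V_1})\bmod\ft$.\\

It is preserved by products and, for families of units, by inverses. For odd primes and invertible matrices the next lemma is a case of the M\"obius--Wall congruence \cite[prop.\ 5]{RW11}. At $2$ the signs need attention.

\begin{lem}\label{wall}
For every square matrix $M$ over $\cO[[P]]$ the family $(M_U)$ satisfies {\rm(C)}.
\end{lem}

\begin{proof}
By continuity we may assume that $M$ is a finite sum $\sum_e\epsilon_ew_eE_{i(e),j(e)}$, with roots of unity $\epsilon_e$ of odd order, elements $w_e\in P$ and matrix units $E_{i,j}$. Let $\cX_U$ be the directed graph with vertices $(i,xU)$ which has, for each $e$ and $xU\in P/U$, an edge from $(j(e),xU)$ to $(i(e),w_exU)$. A {\em cover} $\fc$ is a set of disjoint directed cycles passing through all vertices. It defines a permutation of the vertices, of sign $\sgn(\fc)$. If a cycle starts at $(i,xU)$ and the product of its labels $w_e$ is $w$, we call $x^{-1}wx\in U^\ab$ its holonomy. Let $\wt(\fc)$ be the product of the $\epsilon_e$ over the edges of $\fc$ and of the holonomies of its cycles. The Leibniz formula reads
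\[M_U=\sum_{\fc}\sgn(\fc)\wt(\fc).\]

The group $Q$ acts freely on $\cX_V$ from the right. It preserves signs and conjugates weights. So the covers with trivial stabiliser contribute an element of $\ft$. Since $Q$ is cyclic, the remaining covers are the preimages $\tilde\fc$ of the covers $\fc$ of $\cX_{V_1}$. Consider a cycle of $\fc$ with holonomy represented by $h\in V_1$. If $h\in V$, it lifts to two cycles, whose holonomies are the two conjugates of $h$. Otherwise it lifts to one cycle, of holonomy $h^2$. As $\sigma(\epsilon_e)=\epsilon_e^2$, we get $\wt(\tilde\fc)=\Ver(\wt(\fc))$.

It remains to compare signs. If $\tilde\fc$ has stabiliser $V_1/V$, then changing the sign on its whole orbit changes the sum by $\pm\tr_Q\wt(\tilde\fc)\in\ft$. Otherwise the stabiliser contains a subgroup $V_2/V$ of order $4$, and $\tilde\fc$ and $\fc$ both come from a cover of $\cX_{V_2}$. If the holonomy of one of its cycles generates $V_2/V$, exactly one cycle of $\tilde\fc$ and one of $\fc$ lie above it. If not, both numbers are even. Since $\cX_V$ and $\cX_{V_1}$ have an even number of vertices, $\sgn(\tilde\fc)=\sgn(\fc)$.
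\end{proof}

\subsection{The case of $2$-groups}

For a function $f$ on a finite abelian group we put $\langle\sum a_yy,f\rangle:=\sum a_yf(y)$, and $1_y$ denotes the characteristic function of $y$.

\begin{lem}\label{words}
Let a finite $2$-group $Q$ act on a finite abelian group $A$. Let $y\in A^Q$, and suppose that $\eta(y)=-1$ for some $Q$-invariant character $\eta:A\to\{\pm1\}$. Then $\langle x^m,1_y\rangle\in m|Q|\cO$ for all $x\in\tr_Q\cO[A]$ and $m\geq1$.
\end{lem}

\begin{proof}
Write $x=\sum_{i\in I}c_ia_i$ with a free $Q$-set $I$, an invariant map $i\mapsto c_i\in\cO$ and an equivariant map $i\mapsto a_i\in A$. Then $\langle x^m,1_y\rangle$ is the sum of the $c_{i_1}\cdots c_{i_m}$ over the words $(i_1,\dots,i_m)$ with $a_{i_1}\cdots a_{i_m}=y$. The group $\Z/m\times Q$ acts on these words, the first factor by rotation, and it preserves the summands.

Suppose an element of order $2$ fixes a word. It does not lie in $Q$, so it is of the form $(m/2,q)$. The second half of the word is then the $q$-translate of the first, which gives $\eta(y)=1$. This is false, so the Sylow $2$-subgroup acts freely.
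\end{proof}

Let $\pi:\tilde P\to P$ be a surjection of finite $2$-groups. For $1\neq g\in P$ let $U_g$ and $Z_g$ be the preimages of $\langle g\rangle$ and of the centraliser of $g$. We call $\pi$ {\em adequate} if, for all $g\neq1$, every $y\in U_g^\ab$ above $g$ has cyclic stabiliser in $Z_g/U_g$.

\begin{prop}\label{criterion}
Let $\pi$ be adequate, and let $u:R(\tilde P)\to\overline{\Z}_2^\times$ be $\cO$-admissible and satisfy {\rm(C)}. Then the restriction of $u$ to $R(P)$ lies in $\det(\cO[P]^\times)$.
\end{prop}

\begin{proof}
After multiplying by the determinant of a root of unity of odd order we have $u_{\tilde P}\in1+\Jac$. By (C) for pairs of index $2$ the same holds for every $u_U$. Let $\ell$ be the linear form on class functions of $\tilde P$ with $\ell(\chi)=\log u(\chi)$. It is defined over $F$, and
\begin{equation}\label{logind}
\ell(\Ind_U^{\tilde P}f)=\langle\log u_U,f\rangle
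\end{equation}
for all functions $f$ on $U^\ab$. For a $\Z$-valued class function $f$ put $f^{(2)}(h):=f(h^2)$ and
\[L(f):=\ell(f)-\tfrac12\sigma\big(\ell(f^{(2)})\big).\]
We claim that $L(f)\in\cO$ whenever $f$ factors through $P$.

This holds for $f=1$ because $\log(1+2\cO)\subseteq2\cO$. So we may take for $f$ the characteristic function of the preimage of the conjugacy class of some $g\neq1$. Put $U:=U_g$. For $y\in U^\ab$ above $g$ let $W\subseteq Z_g$ be its stabiliser. We view $y$ as a subset of $U$, and $1_y$ as a class function on $W$. Then $f$ is the sum of the functions $f_y:=\Ind_W^{\tilde P}1_y$ over representatives $y$ of the $Z_g$-orbits. An element whose square lies in $y$ belongs to $Z_g$ and fixes $y$, so it belongs to $W$. Hence $f_y^{(2)}=\Ind_W^{\tilde P}(1_y^{(2)})$.

Let $\eta$ be the character of order $2$ of $U$ which factors through $\langle g\rangle$. It is $W$-invariant and $\eta(y)=-1$. If $W=U$, then $1_y^{(2)}=0$, so $L(f_y)=\langle\log u_U,1_y\rangle$.

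If $W\neq U$, then $(U,W)$ is a cyclic pair by adequacy. The function $1_y^{(2)}$ is supported on $U_1$ and agrees there with $1_y\circ\ver$. Indeed $\ver(h)=h^2$ for $h\in U_1\setminus U$, while for $h\in U$ both $h^2$ and $\ver(h)$ are killed by $\eta$. Thus
\[[W:U]\,f_y=\Ind_U^{\tilde P}1_y,\qquad[W:U_1]\,f_y^{(2)}=\Ind_{U_1}^{\tilde P}(1_y\circ\ver),\]
and \eqref{logind} gives $L(f_y)=[W:U]^{-1}\langle\log(u_U/\Ver(u_{U_1})),1_y\rangle$. Using (C), in both cases we have
\[L(f_y)=[W:U]^{-1}\langle\log(1+x),1_y\rangle\]
with a topologically nilpotent $x\in\tr_{W/U}\cO[U^\ab]$. Lemma \ref{words}, applied to each term of the logarithmic series, proves the claim.

From now on we restrict $u$ and $\ell$ to $P$; condition (C) passes to this quotient. We view $\ell$ as an element of the vector space $F[\Conj P]$ on the conjugacy classes. Let $\Psi$ be the $\sigma$-semilinear endomorphism of this space induced by squaring. The claim says that $(1-\frac12\Psi)\ell\in\cO[\Conj P]$. By \cite[thm.\ 6.6]{Ol}, an element of $\cO[\Conj P]$ lies in the image of the Oliver--Taylor logarithm $(1-\frac12\Psi)\circ\log$ on $K_1(\cO[P])$ if and only if its image in $\cO[P^\ab]$ has the corresponding property. In our case that image is the Oliver--Taylor logarithm of $u_P$. So there is a $v\in1+\Jac(\cO[P])$ with $(1-\frac12\Psi)(\ell-\log v)=0$. As $\Psi$ preserves a lattice, $1-\frac12\Psi$ is injective, and $\ell=\log v$.

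Put $w:=u/\det(v)$. It satisfies (C) by Lemma \ref{wall}. Each $w_U$ is a principal unit of finite order, so $w_U\in\pm U^\ab$ by \cite[thm.\ 7.3]{Ol}. Multiplying $v$ by an element of $\pm P$ we arrange that $w_P=1$. Suppose that $w_U=1$, and let $V$ be the kernel of a character $\eta$ of $U$ of order $2$. By (C) the element $w_V-1$ is a trace, so its coefficient at the identity is even. Hence $w_V=\pm1$. The sign is
\[w(\Ind_V^P1)=w(\Ind_U^P1)\,w(\Ind_U^P\eta)=1.\]
By induction on the index all $w_U$ equal $1$, and so $w=1$.
\end{proof}

\begin{lem}\label{adequate}
Every totally real finite Galois $2$-extension $L/K$ of number fields lies in another such extension $\tilde L/K$ for which $\Gal(\tilde L/K)\to\Gal(L/K)$ is adequate.
\end{lem}

\begin{proof}
Let $\Pi$ be the Galois group of the maximal totally real pro-$2$ extension of $K$. We first show that for open subgroups $U\lhd W$ of $\Pi$, with $Q=W/U$, the transfer maps $W^\ab$ onto $(U^\ab)^Q$.

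Let $K'$ be the fixed field of $U$. The kernel of the reciprocity map onto $G_{K'}^\ab$ is the connected component of the id\`ele class group, and its first $Q$-cohomology vanishes \cite[\S 8.2]{NSW}. The complex conjugations in $G_{K'}^\ab$ are independent by weak approximation, and $Q$ permutes them freely. So they generate an induced module. The group $U^\ab$ is the pro-$2$ part of the quotient by this module. Hence every $Q$-invariant element of $U^\ab$ comes from a $Q$-invariant id\`ele class, that is, from an id\`ele class of the fixed field of $W$. It is therefore a transfer.

Now let $\pi:\Pi\to\Gal(L/K)$ be the projection and $g\neq1$. Suppose that $y\in U_g^\ab$ lies above $g$ and is fixed by $W$, where $U_g\subseteq W\subseteq Z_g$. Then $y=\ver(h)$ with $h\in W$. The transfer from $\pi(W)$ to its central subgroup $\langle g\rangle$ is the power map, so $g=\pi(h)^{[W:U_g]}$. As $g\neq1$, the order of $\pi(h)$ equals $|\pi(W)|$. Thus $W/U_g$ is cyclic.

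So for each of the finitely many pairs $(g,W)$ with $W/U_g$ non-cyclic there is no $W$-fixed point above $g$. By compactness the same holds in every sufficiently large finite quotient of $\Pi$.
\end{proof}

\subsection{The general case}

Reductions of the following kind are well known (cf.\ \cite{RW11}, \cite{JN}). A finite group is {\em $2$-elementary} if it is the direct product of a cyclic group of odd order and a $2$-group.

\begin{lem}\label{elementary}
Let $G$ be finite and $u:R(G)\to\overline{\Z}_2^\times$ be $\Z_2$-admissible. If $u\circ\Ind_H^G\in\det(\Z_2[H]^\times)$ for all $2$-elementary subgroups $H$, then $u\in\det(\Z_2[G]^\times)$.
\end{lem}

\begin{proof}
Let $l$ be the odd part of $|G|$ and $F=\Q_2(\mu_l)$. By \cite[\S 12.6]{Se} we can write $l=\sum_H\Ind_H^G\phi_H$, where the $H$ are $2$-elementary and the $\phi_H$ are virtual characters realisable over $F$. Then $u(\chi)^l=\prod_Hu(\Ind_H^G(\phi_H\cdot\chi|_H))$. Tensoring with lattices and induction are defined on $K_1$, so $u^l\in\det(\cO[G]^\times)$. Taylor's fixed point theorem \cite[chap.\ 8]{Ta} states that the $\Gal(F/\Q_2)$-invariants of this group are $\det(\Z_2[G]^\times)$. Hence $u^l$ lies in the latter.

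The kernel of the decomposition map $R(G)\to G_0(\overline{\F}_2[G])$ is generated by the elements $\Ind_H^G(\theta-\theta')$ with congruent linear characters $\theta,\theta'$ \cite[prop.\ 1.8]{De}. By admissibility the reduction of $u$ therefore is an equivariant homomorphism $G_0(\overline{\F}_2[G])\to\overline{\F}_2^\times$, i.e.\ an element of $K_1(\Z_2[G]/\Jac)$. Lifting it to a unit we may assume that $u$ has values in the principal units. Then $u$ lies in the closed subgroup generated by $u^l$.
\end{proof}

\section{The main conjecture}

\subsection{The statement}

Let $K$ be a totally real number field, $K_\infty$ its cyclotomic $\Z_2$-extension, $\Gamma=\Gal(K_\infty/K)$, and $\kappa$ the $2$-adic cyclotomic character. We fix an isomorphism $\mathbb{C}\cong\mathbb{C}_2$. The letter $\cL$ always denotes a totally real Galois extension of $K$ which contains $K_\infty$ and is finite over it. Put $\cG:=\Gal(\cL/K)$ and $\La:=\Z_2[[\cG]]$. We fix a central open subgroup $\Gamma_0\cong\Z_2$ of $\cG$. The word torsion refers to $\Z_2[[\Gamma_0]]$, and $\cQ(\cG)$ arises from $\La$ by inverting the nonzero elements of this ring.

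Let $S$ be a finite set of places of $K$ containing the infinite places and those ramified in $\cL$. Let $G_S=\Gal(K_S/K)$ be the group of the maximal extension unramified outside $S$. Let $\La^\sharp$ be $\La$ with $g\in G_S$ acting by right multiplication by $g^{-1}$, and put
\[C_S:=R\Gamma_c(\cO_{K,S},\La^\sharp(1)).\]
As in \cite{BF}, compact support is defined with ordinary cohomology at the real places. This complex is represented by finitely generated projective modules in degrees $1,2,3$, and its formation commutes with change of coefficient ring (cf.\ \cite{FK}). We write $C_\bullet(G_S,\La)$ for the complex computing continuous homology. Its $H_0$ is $\Z_2$. Its $H_1$ is the Galois group $X_S$ of the maximal abelian pro-$2$ extension of $\cL$ unramified outside $S$. We normalise $\partial:K_1(\cQ(\cG))\to K_0(\La,\cQ(\cG))$ so that a matrix over $\La$ goes to the class of its cokernel.

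\begin{lem}\label{complex}
The complex $C_S[3]$ is isomorphic to the truncation of $C_\bullet(G_S,\La)$ to homological degrees $\leq1$. Its cohomology is torsion, and there is a $\xi\in K_1(\cQ(\cG))$ with $\partial(\xi)=[C_S]$.
\end{lem}

\begin{proof}
Global duality \cite[\S 5.7]{Ne} identifies $C_\bullet(G_S,\La)$ with the variant of $C_S[3]$ formed with Tate cohomology at the real places. This gives a morphism $C_S[3]\to C_\bullet(G_S,\La)$ whose cone has homology killed by $2$ and concentrated in degrees $\geq3$. The groups $H_1(G_S,\La)$ and $H_2(G_S,\La)$ are torsion by the weak Leopoldt theorem for cyclotomic extensions. Hence $C_S$ has torsion cohomology. In particular $H^1(C_S)$ vanishes, being contained in a projective module. This gives the first assertion.

A class in $K_0(\La)=K_0(\Z_2[\cG/\Gamma_0])$ is determined by its restrictions to the subgroups $J\times\Gamma_0$ with $J$ cyclic of odd order. Their Iwasawa algebras are products of local domains, over which a perfect torsion complex has class zero. So $[C_S]$ lies in the image of $\partial$.
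\end{proof}

Put $\cQ^c:=\overline{\Q}_2\otimes_{\Q_2}\cQ(\Gamma)$ and let $\bar g\in\Gamma$ be the image of $g\in\cG$. For a character $\chi$ the map $g\mapsto\rho_\chi(g)\bar g$ extends to $\cQ(\cG)\to M_{\chi(1)}(\cQ^c)$. Taking determinants defines
\[\Det:K_1(\cQ(\cG))\to\Hom(R(\cG),\cQ^{c\times}).\]
The $2$-adic Artin $L$-functions \cite{Gr} form an element $\Phi_S$ of the right hand side. It is characterised by $\kappa^k(\Phi_S(\chi))=L_S(1-k,\chi)$ for even $k\geq2$.\\

\noindent{\bf Main conjecture:} There is a $\zeta\in K_1(\cQ(\cG))$ with $\Det(\zeta)=\Phi_S$ and $\partial(\zeta)=[C_S]$.

\subsection{The abelian case}

For abelian $\cG$ one has $\Phi_S=\Det(\lambda)$, where $\lambda\in\cQ(\cG)^\times$ is the pseudomeasure of Deligne, Ribet and Serre \cite{DR}. It satisfies $(\chi\kappa^k)(\lambda)=L_S(1-k,\chi)$ whenever $k\geq1$, $\chi$ has finite order and $\chi\kappa^k$ factors through $\cG$.

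Let $E/K$ be a finite abelian CM extension unramified outside $S$, with complex conjugation $c$, and put $R_E:=\Z_2[\Gal(E/K)]/(1+c)$. The leading terms of the $L_S(s,\chi)$ at $s=0$, together with the Dirichlet regulator, define the zeta element $z_E$ in the scalar extension to $\mathbb{C}_2$ of $\det_{R_E}^{-1}R\Gamma_c(\cO_{K,S},R_E^\sharp)$. We need two formal properties of it. The $z_E$ are compatible with projection as $E$ varies. And if $\chi$ is odd with $L_S(0,\chi)\neq0$, then the $\chi$-component of the complex is acyclic, and the resulting trivialisation sends $z_E$ to $L_S(0,\chi)$. The $2$-part of the minus ETNC is the following statement.

\begin{thm}[{\cite[thm.\ 1]{DKS}}]\label{dks}
The element $z_E$ is an $R_E$-basis of $\det_{R_E}^{-1}R\Gamma_c(\cO_{K,S},R_E^\sharp)$.
\end{thm}

\begin{cor}\label{abelian}
If $\cG$ is abelian, then $\partial(\lambda)=[C_S]$.
\end{cor}

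\begin{proof}
Let $E$ run through the finite CM extensions of $K$ in $\cL(i)=\cL(\mu_{2^\infty})$. The map $g\mapsto\kappa(g)^{-1}g|_{\cL}$ identifies $\varprojlim R_E$ with $\La$, and $\varprojlim R_E^\sharp$ with $\La^\sharp(1)$. So $z:=\varprojlim z_E$ is a basis of $\det_\La^{-1}C_S$. Its image $\xi\in\cQ(\cG)^\times$ satisfies $\partial(\xi)=[C_S]$. The decomposition groups of the finite places are open, so $L_S(0,\chi)\neq0$ for all but finitely many odd $\chi$. For these, $\xi$ and $\lambda$ have the same value at $\chi\kappa$. Hence $\xi=\lambda$.
\end{proof}

\subsection{The obstruction}

For general $\cG$ choose $\xi$ as in Lemma \ref{complex}. For an open subgroup $U$ with fixed field $K_U$, let $\lambda_U$ be the pseudomeasure of the extension of $K_U$ with group $U^\ab$. Let $\xi_U\in\cQ(U^\ab)^\times$ be obtained from $\xi$ by restriction and projection. By Shapiro's lemma and Corollary \ref{abelian},
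\begin{equation}\label{defu}
u_U:=\lambda_U/\xi_U\in\Z_2[[U^\ab]]^\times.
\end{equation}
The value of $\Phi_S/\Det(\xi)$ at $\Ind_U^{\cG}\theta$ is the image of $u_U$ under $h\mapsto\theta(h)\bar h$. By Brauer induction all values of $\Phi_S/\Det(\xi)$ are therefore units of $\overline{\Z}_2\otimes\Z_2[[\Gamma]]$. Composing with the augmentation we obtain a $\Z_2$-admissible homomorphism $u:R(\cG)\to\overline{\Z}_2^\times$ with family \eqref{defu}.

The class of $u$ modulo $\det(\La^\times)$ does not depend on $\xi$, since $\La^\times$ surjects onto $K_1(\La)$. Nor does it depend on $S$. For let $v\notin S$ have Frobenius $\varphi_v$, and put $e_v:=1-(\mathrm{N}v)^{-1}\varphi_v$. The cone of $C_{S\cup\{v\}}\to C_S$ is $\La\xrightarrow{e_v}\La$ in degrees $0,1$. So $\xi$ may be replaced by $e_v\xi$, while $\Phi_S$ is multiplied by $\Det(e_v)$. The construction is also compatible with restriction to open subgroups and with shrinking $\cL$.

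Thus for a totally real finite Galois extension $L/K$ with group $G$ we obtain a well-defined class
\[\Omega(L/K):=u|_{R(G)}\bmod\det(\Z_2[G]^\times),\]
computed with any $\cL\supseteq L$.

\begin{lem}\label{reduction}
Suppose that $\Omega(L/K)=1$ for all totally real $L/K$ with $2$-elementary Galois group. Then the main conjecture holds for all $\cL/K$.
\end{lem}

\begin{proof}
By Lemma \ref{elementary} all classes $\Omega(L/K)$ are trivial. The group $\La^\times$ is compact and surjects onto $\Z_2[G]^\times$ for each finite quotient $G$ of $\cG$. So $u=\det(v)$ for some $v\in\La^\times$. Let $\eta$ be a character of $\Gamma$ of finite order. The values of $(\Phi_S/\Det(\xi))(\chi)$ and $\Det(v)(\chi)$ at $\eta$ are $u(\chi\eta)$ and $\det(v)(\chi\eta)$, so they agree. Hence $\Phi_S=\Det(v\xi)$, and we take $\zeta:=v\xi$.
\end{proof}

\section{Tame deformations}

In this section $\cG=J\times\cP$, with $J$ cyclic of odd order and $\cP$ a pro-$2$ group. We fix a character $\psi$ of $J$ and put $\cO:=\Z_2[\psi]$. Changing notation, $\La$ now denotes the direct factor $\cO[[\cP]]$ of $\Z_2[[\cG]]$ belonging to $\psi$, and all objects are replaced by their $\psi$-components. In particular $u$ is the $\cO$-admissible homomorphism $\chi\mapsto u(\psi\chi)$ on $R(\cP)$, and for $U\subseteq\cP$ the symbols $K_U$ and $\lambda_U$ refer to $J\times U$. We enlarge $S$ so that $\cO_{K,S}$ is a principal ideal domain. Our goal is condition (C) for $u$.

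\subsection{Removing the real places}

For $v\mid\infty$ the decomposition group $G_v$ acts trivially on $\La$. So $C_\bullet(G_v,\La)$ is the direct sum of $\La$ and a reduced complex $\tilde C_\bullet(G_v,\La)$ in positive degrees. Put
\[\bar C:=\mathrm{cone}\Big(\bigoplus_{v\mid\infty}\tilde C_\bullet(G_v,\La)\to C_\bullet(G_S,\La)\Big).\]
For a compact $\La$-module $Y$ let $H^i_S(Y)$ be the cohomology of $R\Hom_\La(\bar C,Y)$. Then $H_S^0(Y)=H^0(G_S,Y)$, and there is an exact sequence
\begin{equation}\label{les}
0\to H^1_S(Y)\to H^1(G_S,Y)\to\bigoplus_{v\mid\infty}H^1(G_v,Y)\to H^2_S(Y)\to H^2(G_S,Y)\to\cdots.
\end{equation}
By the Poitou--Tate theorem \cite[(8.6.10)]{NSW}, restriction to the real places is surjective in degree $2$ and bijective in higher degrees. Hence $H_S^i(Y)=0$ for $i\geq3$.

Choose $g\in G_S$ with $\bar g\neq1$, and denote its image in $\La$ by the same letter. The element $g-1$ is invertible in the total ring of fractions.

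\begin{lem}\label{matrix}
There is a matrix $M\in M_r(\La)$ such that we may take
\[\xi=[2^{[K:\Q]}]\,[M]\,[g-1]^{-1}.\]
Moreover, $R\Hom_\La(\bar C,Y)$ sits in an exact triangle with the complexes $Y^r\xrightarrow{M}Y^r$ in degrees $1,2$ and $Y\xrightarrow{g-1}Y$ in degrees $0,1$.
\end{lem}

\begin{proof}
The homomorphism $\hat\Z\to G_S$ given by $g$ induces a morphism $[\La\xrightarrow{g-1}\La]\to\bar C$. Let $D$ be its cone. The cohomology of $R\Hom_\La(D,\F)$ is finite and vanishes outside degrees $1,2$. As $\La$ is local, the minimal model of $D$ consists of two finitely generated free modules, in homological degrees $2$ and $1$. The homology of $D$ is torsion. So the two ranks agree and the differential $M$ is injective. This gives the triangle. It also gives $-[\bar C]=\partial[M]-\partial[g-1]$ and $H_i(\bar C)=0$ for $i\geq2$. Consequently
\[0\to(\La/2)^{[K:\Q]}\to X_S\to H_1(\bar C)\to0\]
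is exact, and Lemma \ref{complex} shows that $[C_S]=[K:\Q]\,[\La/2]-[\bar C]$.
\end{proof}

With $\tilde\lambda_U:=2^{-[K_U:\Q]}\lambda_U$ the definition \eqref{defu} now reads
\begin{equation}\label{basic}
\tilde\lambda_U\,(g-1)_U=u_U\,M_U.
\end{equation}

\subsection{Auxiliary primes}

Let $\T$ be the quotient $\F[[\Gamma]]=\F[[T]]$ of $\La$, viewed as a $G_S$-module, and let $\W:=\Hom(\T,\mu_2)$. By Lemma \ref{matrix} the finitely generated $\F[[T]]$-modules $H_S^1(\T)$ and $H_S^2(\T)$ have the same rank $\rho$. Every finite place has open decomposition group in $\Gamma$. So the groups $H^0(K_v,\W)$ for finite $v$ are finite, and so is the cohomology of the residue field of any $v\notin S$ with coefficients in $\T$. By the Gysin sequence $\rho$ is therefore unchanged when $S$ is enlarged.

For a discrete module $Z$ let $\Sel_S(Z)\subseteq H^1(G_S,Z)$ be the group of classes which vanish at all {\em finite} places of $S$. For finite $Y$ and $Y^*=\Hom(Y,\mu_2)$ we have
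\begin{equation}\label{pt}
\#\ker\Big(H_S^2(Y)\to\bigoplus_{v\in S,\ v\nmid\infty}H^2(K_v,Y)\Big)=\#\Sel_S(Y^*).
\end{equation}
Indeed, by \eqref{les} this kernel is built from the everywhere locally trivial classes in $H^2(G_S,Y)$ and from the cokernel of $H^1(G_S,Y)\to\bigoplus_{v\mid\infty}H^1(G_v,Y)$. By Poitou--Tate duality these two groups are dual to the kernel and to the image of $\Sel_S(Y^*)\to\bigoplus_{v\mid\infty}H^1(G_v,Y^*)$.

Let $K'$ be the extension of $K$ generated by the field cut out by $\psi$ and by $\mu_{2^\infty}$. Let $K''\subseteq K_S$ arise from $K'$ by adjoining all $2$-power roots of all $S$-units of $K$. The group $N:=\Gal(K_S/K'')$ acts trivially on $\T$ and $\W$, so cohomology classes can be evaluated at its elements. Fix linearly independent classes $x_1,\dots,x_\rho\in H_S^1(\T)$.

\begin{lem}\label{elements}
There are $h_1,\dots,h_\rho\in N$ such that $\det(x_j(h_i))\neq0$ and such that only finitely many classes in $\Sel_S(\W)$ vanish at all $h_i$.
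\end{lem}

\begin{proof}
The group $\Gal(K''/K')$ is a finitely generated $\Z_2$-module. Choose an element $\gamma$ of the abelian group $\Gal(K'/K)$ which has $\bar\gamma\neq1$ and acts trivially on $\Gal(K''/K')/2$. For $Z=\T$ or $\W$, the element $\gamma-1$ acts on $Z$ as a nonzero element of $\F[[T]]$. This element kills both $H^1(K'/K,Z)$ and $\Hom(\Gal(K''/K'),Z)^{\Gal(K'/K)}$. By inflation and restriction the kernel of $H^1(G_S,Z)\to\Hom(N,Z)$ is thus killed by a power of $T$. So it is finite.

Every class in $\Sel_S(\W)[T^m]$ lifts to $H^1(G_S,\W[T^m])$, and the local components of a lift at the finite $v\in S$ come from $H^0(K_v,\W)$. Together with \eqref{pt} this gives
\[\dim_\F\Sel_S(\W)[T^m]\leq\dim_\F H^2_S(\T/T^m)+O(1)=\rho m+O(1).\]
So the Pontryagin dual $\Sel_S(\W)^\vee$ has rank at most $\rho$.

Evaluation defines group homomorphisms $\alpha:N\to\E^\rho$, $h\mapsto(x_j(h))_j$, and $\beta:N\to\Sel_S(\W)^\vee\otimes\E$. By the first paragraph their images span the targets. A group is not the union of two proper subgroups. Hence we can choose the $h_i$ successively so that each one enlarges the span of the previous $\alpha$-values and, as long as that span is proper, the span of the previous $\beta$-values.
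\end{proof}

Suppose that $S'\supseteq S$ and that $b:G_{S'}\to\Delta_n$ is trivial at the real places and totally ramified at some prime outside $S$. Let $\cL'$ be the composite of $\cL$ and the field cut out by $b$. It is totally real, and its Galois group over $K$ is $J\times\cP\times\Delta_n$. Let $M'$ be a matrix as in Lemma \ref{matrix} for $(\cL',S')$, and let $\overline{M'}$ be its image under $\La[\Delta_n]\to\E[\Delta_n]=\E[t]/(t^{2^n})$.

\begin{prop}\label{tame}
If $\rho>0$, then for every $n\geq1$ one can choose $S'$ and $b$ so that $\det\overline{M'}$ is a unit multiple of $t^\rho$.
\end{prop}

\begin{proof}
Take the $h_i$ of Lemma \ref{elements}. Let $c_1$ be the $T$-adic valuation of $\det(x_j(h_i))$. Let $c_2$ be the sum of the $\F$-dimensions of the finite group in that lemma, of $H^0(K,\W)$, and of the $H^0(K_v,\W)$ for the finite $v\in S$. Fix $m>c_1+c_2$.

By Chebotarev's theorem there are distinct primes $q_1,\dots,q_\rho\notin S$ with Frobenius elements $\varphi_i\in G_S$ so close to the $h_i$ that
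\begin{enumerate}
\item $\varphi_i$ acts trivially on $\T/T^m$, on $\mu_{2^n}$ and on the $2^n$-th roots of all $S$-units,
\item $\varphi_i$ and $h_i$ give the same value on each class in the finite groups $H^1(G_S,\T/T^m)$ and $H^1(G_S,\W[T^m])$.
\end{enumerate}
Put $S':=S\cup\{q_1,\dots,q_\rho\}$. Since $\cO_{K,S}$ is principal, the id\`ele class group of $K$ equals
\[\Big(\prod_{v\in S}K_v^\times\times\prod_{v\notin S}\cO_{K_v}^\times\Big)\Big/\cO_{K,S}^\times.\]
By (1) there are surjections $\cO_{K_{q_i}}^\times\to\Delta_n$, and they kill the $S$-units. Their product, extended trivially to the other factors, defines $b$. It is trivial at the real places and totally ramified at every $q_i$.

We next bound the torsion submodule $\mathcal T$ of $H^2_{S'}(\T)$. A class in $\Sel_{S'}(\W[T^m])$ is unramified at the $q_i$, so it lies in $\Sel_S(\W[T^m])$. By (2) it vanishes at the $h_i$. Its image in $\Sel_S(\W)$ therefore lies in the finite group of Lemma \ref{elements}, and the kernel of this map has dimension at most $\dim H^0(K,\W)$. By local duality $\dim H^2(K_v,\T/T^m)$ is at most $\dim H^0(K_v,\W)$ for finite $v\in S$, and it equals $m$ for $v=q_i$. Now \eqref{pt} and the vanishing of $H^3_{S'}$ give
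\[\rho m+\dim\mathcal T/T^m\mathcal T=\dim H^2_{S'}(\T/T^m)\leq\rho m+c_2.\]
As $m>c_2$, it follows that $T^{c_2}\mathcal T=0$.

Let $Y$ be the quotient $\T[t]/(t^2)$ of $\La[\Delta_n]$. It is an extension of $\T$ by $\T$, with connecting map $\delta:H^1_{S'}(\T)\to H^2_{S'}(\T)$. We claim that the $\delta(x_j)$ are linearly independent. If not, there is an $x=\sum a_jx_j$ with $a_j\in\F[[T]]$, not all divisible by $T$, such that $\delta(x)\in\mathcal T$. Then $T^{c_2}\delta(x)=0$.

Restrict to $K_{q_i}$ and reduce modulo $T^m$. There the coefficients are trivial, $x$ is unramified, and $\delta$ is the cup product with the ramified quadratic character $b\bmod2$. The cup product of this character with the unramified quadratic character generates $H^2(K_{q_i},\F_2)$. So $\delta(x)$ has image $x(\varphi_i)$ in $H^2(K_{q_i},\T/T^m)\cong\T/T^m$. By (2) we obtain
\[\sum_ja_jx_j(h_i)\equiv0\bmod T^{m-c_2}\qquad\text{for all }i.\]
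By Cramer's rule every $a_j$ is divisible by $T^{m-c_1-c_2}$. This contradiction proves the claim.

Thus $\delta\otimes\E$ is onto, and $H^2_{S'}(Y)\otimes\E$ has the same dimension $\rho$ as $H^2_{S'}(\T)\otimes\E$. The element $g-1$ acts invertibly on $Y\otimes\E$. So by Lemma \ref{matrix} these two spaces are the cokernels of $\overline{M'}$ modulo $t^2$ and modulo $t$. Hence the Smith normal form of $\overline{M'}$ has $\rho$ diagonal entries equal to $t$ and all others equal to $1$.
\end{proof}

\subsection{Division of the congruences}

The analytic input is the theorem of \cite{RW10}, which is stated there for every prime. We need it for cyclic extensions, where the M\"obius function has only two nonzero values. For a totally real field $k$ let $\tilde\lambda_k$ be $2^{-[k:\Q]}$ times the pseudomeasure on the Galois group $A_k$ of the maximal totally real abelian extension of $k$ unramified outside $S$. Then $(1-h)\tilde\lambda_k\in\Z_2[[A_k]]$ for all $h\in A_k$ (\cite{DR}, \cite[prop.\ 2]{RW10}).

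\begin{thm}[Ritter--Weiss]\label{rw}
Let $k'/k$ be a totally real cyclic extension of $2$-power degree $>1$, unramified outside $S$, with group $Q$. Let $k_1$ be the intermediate field with $[k':k_1]=2$. There is an element of $A_k$ whose transfers $h_1\in A_{k_1}$ and $h\in A_{k'}$ act non-trivially on the cyclotomic $\Z_2$-extensions and satisfy
\[(1-h)\tilde\lambda_{k'}\equiv\ver\big((1-h_1)\tilde\lambda_{k_1}\big)\bmod\tr_Q\Z_2[[A_{k'}]].\]
\end{thm}

\begin{prop}\label{congruence}
The family $(u_U)$ satisfies {\rm(C)}.
\end{prop}

\begin{proof}
Fix a cyclic pair $(V,W)$ in $\cP$. Let $R$ and $n$ be as in Proposition \ref{cancel} for $A=V^\ab$, $Q=W/V$ and $d=\rho\,[\cP:V]$. If $\rho>0$, choose $\cL'$, $S'$ and $M'$ by Proposition \ref{tame}. If $\rho=0$, then $n=0$ and we keep $\cL$, $S$ and $M$. In both cases $\det\overline{M'}$ is a unit multiple of $t^\rho$. Let $u'$ be the resulting homomorphism for $\cL'$. We abbreviate the indices $V\times\Delta_n$ and $V_1\times\Delta_n$ to $V$ and $V_1$.

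Apply Theorem \ref{rw} to $K_V/K_W$ and $S'$, and project to $\cO[[V^\ab]][\Delta_n]$. The transfer acts on $J$ by squaring, so under $\psi$ it becomes $\Ver$. Multiply \eqref{basic} for $V$ by $1-h$. Multiply \eqref{basic} for $V_1$ by $1-h_1$ and apply $\Ver$. The two left hand sides are congruent modulo $\ft[\Delta_n]$, by Theorem \ref{rw} and by Lemma \ref{wall} for $g-1$. On the right we use Lemma \ref{wall} for $M'$ and the equality $\Ver(1-h_1)=1-h$. The result is
\begin{equation}\label{product}
(1-h)\,M'_V\,\big(u'_V-\Ver(u'_{V_1})\big)=0\qquad\text{in }R[\Delta_n].
\end{equation}

The image of $1-h$ in $\E[\Delta_n]$ is a unit, because $\bar h\neq1$. The image of $M'_V$ is the determinant of $M'$ on the representation $\E[\Delta_n]\otimes_\F\F[\cP/V]$. All $[\cP:V]$ composition factors of $\F[\cP/V]$ are trivial. So this determinant is $(\det\overline{M'})^{[\cP:V]}$, a unit multiple of $t^d$. By Proposition \ref{cancel} the last factor in \eqref{product} has augmentation zero in $R$.

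This is the congruence in (C) for the restriction of $u'$ to $R(\cP)$. By subsection 3.3 that restriction differs from $u$ by an element of $\det(\La^\times)$, and such elements satisfy (C) by Lemma \ref{wall}.
\end{proof}

We now drop the assumption on $\cG$.

\begin{thm}\label{main}
Let $K$ be a totally real number field and $\cL/K$ any totally real Galois extension which is finite over the cyclotomic $\Z_2$-extension of $K$. Let $S$ be a finite set of places containing the infinite and the ramified ones. Then there is a $\zeta\in K_1(\cQ(\cG))$ with
\[\Det(\zeta)=\Phi_S\qquad\text{and}\qquad\partial(\zeta)=[C_S].\]
\end{thm}

\begin{proof}
By Lemma \ref{reduction} it suffices to show that $\Omega(L/K)=1$ when $\Gal(L/K)=J\times P$ is $2$-elementary. Lemma \ref{adequate}, applied to $L^J/K$, provides a field $\tilde L$ for which $\tilde P:=\Gal(\tilde L/K)\to P$ is adequate. We compute $\Omega(L/K)$ with $\cL=L\tilde LK_\infty$. Its Galois group is of the form $J\times\cP$, and $\cP$ surjects onto $\tilde P$.

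For each character $\psi$ of $J$, Proposition \ref{congruence} shows that $\chi\mapsto u(\psi\chi)$ satisfies (C) on $\cP$, hence on $\tilde P$. By Proposition \ref{criterion} its restriction to $R(P)$ lies in $\det(\Z_2[\psi][P]^\times)$. Now $\Z_2[J\times P]$ is the product of the rings $\Z_2[\psi][P]$ over the Galois orbits of the $\psi$, and $u$ is Galois equivariant. So $\Omega(L/K)=1$.
\end{proof}

\section{Tamagawa numbers}

Let $E/K$ be a finite Galois CM extension with group $G$ and complex conjugation $c$. Let $k\geq1$ and
\[\mathfrak A_k:=\Z[G]/(c-(-1)^k),\qquad R:=\Z_2\otimes\mathfrak A_k.\]
For $S$ containing the infinite, the $2$-adic and the ramified places consider the perfect complex $R\Gamma_c(\cO_{K,S},R^\sharp(1-k))$. Over $\mathbb{C}_2$ its determinant, in the sense of \cite{BF} and \cite{FK}, has a canonical trivialisation. For $k\geq2$ this comes from the finiteness of the cohomology, and for $k=1$ from the Dirichlet regulator. Scaling it by the leading terms of the $L_S(s,\chi)$ at $s=1-k$ gives the {\em zeta trivialisation}. The $2$-part of the ETNC \cite{BF} for the pair $(h^0(\mathrm{Spec}\,E)(1-k),\mathfrak A_k)$ says that the zeta trivialisation comes from a trivialisation over $R$.

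\begin{thm}\label{etnc}
For every finite Galois CM extension $E/K$ and every $k\geq1$ the $2$-part of the ETNC holds for $(h^0(\mathrm{Spec}\,E)(1-k),\mathfrak A_k)$.
\end{thm}

\begin{proof}
Let $\cL$ be the maximal totally real subfield of $E(\mu_{2^\infty})$. The map $g\mapsto\kappa(g)^kg|_E$ sends $c$ to $1\in R$. So it defines a homomorphism $\La=\Z_2[[\cG]]\to R$, under which $C_S$ becomes the above complex. The element $\zeta$ of Theorem \ref{main} gives a trivialisation of the determinant of $C_S$ over $\La$, and hence a trivialisation $\tau$ over $R$. The ratio of $\tau$ and the zeta trivialisation is an element $w\in K_1(\mathbb{C}_2\otimes R)$. We view $w$ as a multiplicative function on the virtual characters of $G$ on which $c$ acts by $(-1)^k$. It suffices to show that $w=1$.

By Brauer induction these characters are generated by the $\Ind_H^G\theta$ with $c\in H$ and $\theta$ linear, $\theta(c)=(-1)^k$. Both trivialisations are compatible with induction and inflation. So we may replace $K$ by the totally real field $E^H$ and pass to the abelianisation of the corresponding open subgroup of $\cG$. Then $\zeta$ becomes $\lambda$.

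For $k\geq2$ the complex is acyclic at $\theta\kappa^k$, and $w(\theta)=1$ is the interpolation formula $(\theta\kappa^k)(\lambda)=L_S(1-k,\theta)$. For $k=1$ we saw in the proof of Corollary \ref{abelian} that the trivialisation given by $\lambda$ is the limit of the zeta elements. So it specialises to the zeta trivialisation at every odd $\theta$, including those with $L_S(0,\theta)=0$.
\end{proof}

\begin{cor}\label{birchtate}
Let $L/K$ be a totally real finite Galois extension with group $G$, and let $k\geq2$ be even. Then the $2$-part of the ETNC holds for $(h^0(\mathrm{Spec}\,L)(1-k),\Z[G])$. If the Sylow subgroups of $G$ of odd order are abelian, for example if $G$ is a $2$-group, then the whole conjecture holds for this pair.
\end{cor}

\begin{proof}
Apply Theorem \ref{etnc} to $E=L(i)$, for which $\mathfrak A_k=\Z[G]$. For an odd prime $p$ with abelian Sylow $p$-subgroup the $p$-part is \cite[thm.\ 1.3]{JN}.
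\end{proof}

\begin{rem}
For $k=2$ this is the equivariant refinement of the Birch--Tate conjecture; see \cite{Ko} for the relation of the latter to the classical $2$-adic main conjecture. When $G$ is abelian only Corollary \ref{abelian} is needed at the prime $2$, so that case should be regarded as a consequence of \cite{DKS}.
\end{rem}

\end{document}
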